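# Sharp small cap decoupling into cubes for the paraboloid in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guth, Maldague and Oh proved sharp small cap decoupling for the paraboloid in $\mathbb R^n$ when $|\vec\alpha|\le n/2$, and conjectured it for all $|\vec\alpha|\le n-1$. For caps lying over cubes of side $R^{-\alpha}$, their theorem covers $\alpha\le\frac12+\frac1{2(n-1)}$. We prove the conjecture for cubes in the whole range $\frac12\le\alpha\le1$, in every dimension. The inputs are refined decoupling and the Fourier restriction theorem recently obtained by OpenAI. The main new step is an induction on scales, governed by a biased random walk, which turns the single exponent $2+\frac2{n-1}$ into all the critical exponents $2+\frac2{(n-1)\alpha}$.

## 1. Introduction

Let $n\ge2$ and $d=n-1$. Let $\mathcal N_R$ be the $R^{-1}$-neighbourhood of $\{(\xi,|\xi|^2):\xi\in[-1,1]^d\}$. For $\vec\alpha\in[\frac12,1]^d$ put $|\vec\alpha|=\sum_i\alpha_i$. Tile $\mathbb R^d$ by the lattice translates $B$ of $\prod_i[0,R^{-\alpha_i}]$, and let $\Gamma_{\vec\alpha}$ be the family of caps $\gamma=(B\times\mathbb R)\cap\mathcal N_R$. Write $\mathcal P_\gamma$ for the Fourier projection to $\gamma$.

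The small cap conjecture [GMO] asserts that, for Schwartz functions $F$ with $\operatorname{supp}\widehat F\subset\mathcal N_R$,

$$\|F\|_{L^p(\mathbb R^n)}\le C_{p,\epsilon}R^{|\vec\alpha|(\frac12-\frac1p)+\epsilon}\Big(\sum_{\gamma\in\Gamma_{\vec\alpha}}\|\mathcal P_\gamma F\|_{L^p(\mathbb R^n)}^p\Big)^{1/p}\tag{1}$$

whenever $2\le p\le2+2/|\vec\alpha|$. This range of $p$ cannot be enlarged.

### Previous results

The case $\vec\alpha=(\frac12,\dots,\frac12)$ follows from the Bourgain–Demeter theorem [BD]. Demeter, Guth and Wang [DGW] proved the conjecture for $n=2$. Guth, Maldague and Oh [GMO, Theorem 1.1] proved it for $|\vec\alpha|\le n/2$. They also showed [GMO, Proposition 1.5] that the case $\vec\alpha=(1,\dots,1)$ is equivalent to the restriction estimate

$$\|Eg\|_{L^p(\mathbb R^{d+1})}\le C_p\|g\|_{L^p}\qquad\text{for all }p>p_0:=2+\tfrac2d.\tag{R}$$

Here $Eg(x,t)=\int_{|\xi|\le1}g(\xi)\,e(x\cdot\xi+t|\xi|^2/2)\,d\xi$ and $e(s)=e^{2\pi is}$.

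The October 2026 manuscript [O] proves the local smoothing conjecture in every dimension, and with it (R). See [O2] for an exposition and [W, §1.1] for this consequence. The reverse square function estimate at $p_0$ has also been obtained recently: see [Te] for $n=3$ and [SF] for all $n$. That estimate fails above $p_0$, whereas the critical exponent in (1) exceeds $p_0$ unless $\vec\alpha=(1,\dots,1)$.

To my knowledge, then, the conjecture was known only for $|\vec\alpha|\le n/2$ and for $\vec\alpha=(1,\dots,1)$. For cubes, $\vec\alpha=(\alpha,\dots,\alpha)$, the interval $\frac12+\frac1{2d}<\alpha<1$ was open in every dimension $n\ge3$.

### New results

**Theorem 1.** *Let $n\ge2$, $\vec\alpha\in[\frac12,1]^{n-1}$ and $\alpha=\max_i\alpha_i$. Then (1) holds for*
$$2\le p\le2+\frac{2}{(n-1)\alpha}.$$
*In particular, the small cap conjecture holds, in its full sharp range of $p$, for $\vec\alpha=(\alpha,\dots,\alpha)$ and every $\alpha\in[\frac12,1]$.*

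We use [O] only through the statement (R), in the same dimension. So, independently of [O], we prove that the restriction conjecture is equivalent to the small cap conjecture for cubes of all sizes.

When the $\alpha_i$ are unequal, Theorem 1 does not reach the conjectured endpoint. That case remains open for $|\vec\alpha|>n/2$.

**Corollary 2.** *Let $0\le\sigma\le1$, let $J$ be an interval of length $N^{-\sigma}$, and let $2\le p\le2+\frac{4-2\sigma}d$. Then*
$$\frac1{|J|}\int_J\int_{[0,1]^d}\Big|\sum_{k\in\{0,\dots,N-1\}^d}a_k\,e(k\cdot x+|k|^2t)\Big|^pdx\,dt\le C_\epsilon N^{d(\frac p2-1)+\epsilon}\sum_k|a_k|^p.$$

The range of $p$ is sharp, as $a_k\equiv1$ and $J=[0,N^{-\sigma}]$ show. The theorem of [GMO] gives this for $\sigma\le2/n$.

### Outline

The right side of (1) controls averages of the phase space density of a Schrödinger wave over long thin cells. When we pass to a time interval that is $\Lambda^2$ times shorter and rescale, a density bound can be carried along in two ways.

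- The first costs nothing, but makes the cell $\Lambda$ times longer.
- The second uses (R) and makes the cell $\Lambda$ times shorter. It may raise the density by a factor $\beta$, but only on a fraction $\beta^{-1/d}$ of the mass.

At each scale we use the second way with probability $\alpha$. The density then rises by $\beta^\alpha$ in geometric mean, which the loss of mass cancels exactly at $p=2+\frac2{d\alpha}$. The drift of the resulting random walk produces exactly the cells dual to caps of side $R^{-\alpha}$.

This argument is in Section 5. Sections 3 and 4 put (R) into the form it needs. Sorting wave packets at each scale is in the spirit of the pruning in [GMW].

## 2. Preliminaries

We write $A\lessapprox B$ if $A\le C_\epsilon R^\epsilon B$ for every $\epsilon>0$. Constants may depend on $d$, on the exponents and on fixed cutoff functions. Define $U_t$ by $\widehat{U_tf}(\xi)=e(t|\xi|^2/2)\hat f(\xi)$.

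Fix $\varphi$ with $\hat\varphi\in C_c^\infty((-1,1)^d)$ and $\sum_{k\in\mathbb Z^d}|\hat\varphi(\xi-k)|^2=2^{-d}$. For $T=(x_T,\xi_T)\in\frac12R^{1/2}\mathbb Z^d\times R^{-1/2}\mathbb Z^d$, put
$$\varphi_T(x)=e(\xi_T\cdot x)\,\varphi(R^{-1/2}(x-x_T)).$$
Every $f\in L^2$ has the wave packet expansion
$$f=\sum_Tc_T\varphi_T,\qquad c_T=R^{-d/2}\langle f,\varphi_T\rangle,\qquad R^{d/2}\sum_T|c_T|^2=\|f\|_2^2.$$

**Refined decoupling** ([GIOW, Theorem 4.2]; see also [GMO, Lemma 3.2]). *Let $\mathbb W$ be a finite set of indices $T$ with $|\xi_T|\lesssim1$ and $|c_T|\sim\mu$. Let $Y$ be a union of $R^{1/2}$-cubes in $\mathbb R^d\times[-2R,2R]$. Suppose each cube meets at most $M\ge1$ of the tubes $\{|x-x_T+t\xi_T|\le R^{1/2+\delta}\}$, $T\in\mathbb W$. Then*
$$\int_Y\Big|\sum_{T\in\mathbb W}c_TU_t\varphi_T\Big|^{2+\frac4d}\lesssim_{\epsilon,\delta}R^\epsilon M^{\frac2d}\mu^{2+\frac4d}R^{1+\frac d2}\,\#\mathbb W.\tag{2}$$

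We use the following interpolation lemma twice.

**Lemma 3.** *Let $\mathcal T$ be a linear map from an $\ell^2$-sum of Hilbert spaces to functions on a measure space, and let $2<p_1<\infty$. Suppose that*
$$\|\mathcal Ta\|_2\lesssim\|a\|_{\ell^2},\qquad\|\mathcal Ta\|_\infty\lesssim R^C\|a\|_{\ell^\infty},\qquad\|\mathcal Ta\|_{p_1}^{p_1}\lessapprox\|a\|_{\ell^\infty}^{p_1-2}\|a\|_{\ell^2}^2.$$
*Then $\|\mathcal Ta\|_p\lessapprox\|a\|_{\ell^p}$ for $2\le p\le p_1$.*

*Proof.* Fixing a unit vector in each summand reduces the claim to scalar sequences. The third hypothesis gives restricted type $(p_1,p_1)$. The Marcinkiewicz theorem, in its restricted type form, then gives the claim for $p<p_1$. Riesz–Thorin interpolation between such a $p$ and $\infty$, with $p\uparrow p_1$, gives it at $p_1$. ∎

## 3. From restriction to local $L^2$ averages

For $\chi\in C_c^\infty(\mathbb R^d)$ write $U_t^\chi=U_t\chi(D)$. Put
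$$\|u\|_{p,R}=\Big(\frac1R\int_{-R}^R\|u(t)\|_p^p\,dt\Big)^{1/p}.$$
Let $w(x)=R^{-d/2}(1+R^{-1/2}|x|)^{-2d-2}$ and $Sf=(|f|^2*w)^{1/2}$. Tile $\mathbb R^d$ by cubes $Q$ of side $R^{1/2}$, and put $f_Q=(|Q|^{-1}\int_Q|f|^2)^{1/2}$. We use three elementary facts.

- On each $Q$, the function $Sf$ is constant up to a bounded factor, and $Sf\gtrsim f_Q$.
- For $2\le p\le\infty$, $\|Sf\|_p\sim\|\sum_Qf_Q1_Q\|_p$. The same holds if $w$ is replaced by a normalized Gaussian of width $R^{1/2}$.
- $\|S(k*f)\|_p\le\|k\|_1\|Sf\|_p$.

**Proposition 4.** *For $f\in L^2$, $\ \|U^\chi f\|_{p_0,R}\lessapprox\|Sf\|_{p_0}$.*

This is a form of the reverse square function estimate, so the inequality itself is not new. We derive it from (R), so that (R) is our only recent input.

*Proof.* **Step 1.** We show that
$$\|U^\chi f\|_{p,R}\lessapprox\|f\|_p,\qquad2\le p\le p_0.\tag{3}$$
This is the pseudoconformal argument of Rogers [Ro]. If $g$ is supported in $B(0,\tau)$ with $\tau\ge1$, the explicit kernel of $U_t$ gives
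$$|U_tg(x)|=|t|^{-d/2}\tau^d\,\big|E[g(\tau\cdot)](\tau x/t,-\tau^2/t)\big|.$$
For $|t|\sim\tau$ the change of variables has Jacobian $\sim1$. So for $p>p_0$, (R) gives
$$\|U_tg\|_{L^p(\mathbb R^d\times\{|t|\sim\tau\})}\lesssim\tau^{d/2-d/p}\|g\|_p.$$
For $|t|\sim\tau$, the kernel of $U_t^\chi$ is $O_A(|x|^{-A})$ on $|x|\ge C\tau$, for every $A$. Cutting $f$ into cubes of side $\sim\tau$ therefore gives the same bound for $U_t^\chi f$, with no support condition.

The times $|t|\le1$ are trivial. Summing over dyadic $\tau\le R$ yields $\|U^\chi f\|_{p,R}\lesssim R^{d/2-(d+1)/p}\|f\|_p$. The exponent tends to $0$ as $p\downarrow p_0$, so interpolation with $L^2$ proves (3).

**Step 2.** Let $\psi_\xi(x)=e(\xi\cdot x)w(x)^{1/2}$. By Plancherel, $Sf(x)=\|f*\psi_\xi(x)\|_{L^2(d\xi)}$. Convolution commutes with $U_t^\chi$. Hence the Hilbert space valued (Marcinkiewicz–Zygmund) extension of (3) gives
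$$\|SU^\chi f\|_{p_0,R}\lessapprox\|Sf\|_{p_0}.\tag{4}$$

**Step 3.** Suppose $\|Sf\|_\infty\le1$ and $K\ge1$. Let $u(t)=U_t^\chi f$ and $Y=\{(x,t):|t|\le R,\ S[u(t)](x)\le K\}$. We claim that
$$\frac1R\int_Y|u|^{2+4/d}\lessapprox K^{4/d}\|f\|_2^2.\tag{5}$$

Expand $\chi(D)f=\sum c_T\varphi_T$; then $|c_T|\lesssim1$. For $|t|\le R$ and $\lambda\ge1$ we have
$$\sum_{T:\ |x-x_T+t\xi_T|\le\lambda R^{1/2}}|c_T|^2\lesssim\lambda^{2d+2}\,S[u(t)](x)^2.\tag{6}$$
To see this, let $\theta(y)=(1+|y-x|^2/R)^{-(d+1)/2}$ and write $c_T=R^{-d/2}\langle\theta u(t),\theta^{-1}U_t\varphi_T\rangle$. After dilating by $R^{1/2}$, the functions $\lambda^{-d-1}\theta^{-1}U_t\varphi_T$ occurring in (6) are time-frequency shifts of a bounded family of Schwartz functions, along a uniformly separated set. By Schur's test they satisfy Bessel's inequality, which gives (6).

The packets with $|c_T|\le R^{-d/2}$ sum to a function that is $O(1)$ pointwise and has $\|\cdot\|_{2,R}$ norm $O(\|f\|_2)$. Their contribution to (5) is acceptable.

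The other packets fall into $O(\log R)$ classes $\mathbb W$ on which $|c_T|\sim\mu$. Cover $Y$ by $R^{1/2}$-cubes that meet it. By (6), we may apply (2) to each class with $M\sim R^{(2d+2)\delta}K^2\mu^{-2}$. Since $R^{d/2}\mu^2\#\mathbb W\lesssim\|f\|_2^2$ and $\delta>0$ is arbitrary, (5) follows.

**Step 4.** Fix $2<p<p_0$ and put $[f]=\|Sf\|_\infty^{1-2/p}\|f\|_2^{2/p}$. Let $A$ be the least constant such that $\|U^\chi f\|_{p,R}\le A[f]$ for all $f\in L^2$. It is finite, because the kernel bound gives
$$\sup_{|t|\le R}\|U_t^\chi f\|_\infty\lesssim R^d\|Sf\|_\infty.\tag{7}$$

Normalize $\|Sf\|_\infty=1$, so that $\|Sf\|_{p_0}^{p_0}\lesssim\|f\|_2^2$. Let $K=R^\eta$ with $\eta>0$, and take $\tilde\chi\in C_c^\infty$ equal to $1$ on $\operatorname{supp}\chi$. Let $J$ be $[0,R]$ or $[-R,0]$. By (4), (5) and Chebyshev's inequality, there is $t_1\in J$ such that $v=U_{t_1}^{\tilde\chi}f$ satisfies
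$$\int(Sv)^{p_0}\lessapprox\|f\|_2^2,\qquad\int_{\{Sv\le K\}}|v|^{2+4/d}\lessapprox K^{4/d}\|f\|_2^2.\tag{8}$$
For $t\in J$ we have $U_t^\chi f=U_{t-t_1}^\chi v$ and $|t-t_1|\le R$. Split $v=g+\sum_{i\ge0}b_i$, where
$$g=v1_{\{Sv\le K,\,|v|\le K^2\}},\qquad b_0=v1_{\{Sv\le K,\,|v|>K^2\}},\qquad b_i=v1_{\{2^{i-1}K<Sv\le2^iK\}}\quad(i\ge1).$$
Then $\|g\|_p\lesssim K^2[f]$. Moreover, for all $i\ge0$,
$$\|Sb_i\|_\infty\lesssim2^iK,\qquad\|b_i\|_2^2\lessapprox(2^iK)^{-2/d}\|f\|_2^2.$$
The first bound holds because $v_Q\lesssim2^iK$ on every cube $Q$ where $b_i$ is not identically zero. The second follows from the second part of (8) when $i=0$. When $i\ge1$ it follows from the first part of (8), since $Sv\sim2^iK$ on those cubes.

Thus $[b_i]\lessapprox(2^iK)^{-(p_0-p)/p}[f]$. Apply (3) to $g$, and the definition of $A$ to each $b_i$. This gives
$$A\lessapprox K^2+K^{-(p_0-p)/p}A.$$
For large $R$ the last term can be absorbed. Since $\eta$ is arbitrary, $A\lessapprox1$.

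Letting $p\uparrow p_0$ and using (7), we get $\|U^\chi f\|_{p_0,R}^{p_0}\lessapprox\|Sf\|_\infty^{p_0-2}\|f\|_2^2$. Lemma 3, with the Hilbert spaces $L^2(Q,dx/|Q|)$ and the target measure $dx\,dt/(R|Q|)$, finishes the proof. ∎

## 4. Phase space densities

The identities recalled here are standard; see [F, Chapters 1 and 4]. Write $Z=(x,\xi)\in\mathbb R^{2d}$. A $2\times2$ matrix acts on $Z$ by acting on each pair $Z_i=(x_i,\xi_i)$. For a column vector $v\in\mathbb R^2$ put $v^{\otimes2}=vv^T$. Inequalities between symmetric matrices are in the sense of quadratic forms.

Let $\phi(x)=2^{d/4}e^{-\pi|x|^2}$, and define
$$Vf(x,\xi)=\int f(y)\phi(y-x)e(-y\cdot\xi)\,dy,\qquad Wf(x,\xi)=\int f(x+\tfrac y2)\overline{f(x-\tfrac y2)}\,e(-y\cdot\xi)\,dy.$$
The map $V:L^2(\mathbb R^d)\to L^2(\mathbb R^{2d})$ is an isometry. The kernel of $VV^*$ has modulus $e^{-\pi|Z-Z'|^2/2}$.

For a positive definite $2\times2$ matrix $\Sigma$, put
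$$G_\Sigma(Z)=2^d(\det\Sigma)^{-d/2}\exp\Big(-2\pi\sum_iZ_i^T\Sigma^{-1}Z_i\Big),\qquad H_\Sigma f=Wf*G_\Sigma.$$
The $G_\Sigma$ are probability densities, and $G_\Sigma*G_{\Sigma'}=G_{\Sigma+\Sigma'}$. For semidefinite $\Sigma$ we read $G_\Sigma$ as a probability measure. We have $H_If=|Vf|^2$. Define
$$N_q(f;\Sigma)=\|H_\Sigma f\|_{L^q(\mathbb R^{2d})},\qquad1\le q\le\infty.$$

For each $g\in SL_2(\mathbb R)$ there is a unitary operator $M_g$ with $W(M_gf)=(Wf)\circ g$. For $u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$ it is $U_t$. For $\operatorname{diag}(\lambda,\lambda^{-1})$ it is $f\mapsto\lambda^{d/2}f(\lambda\cdot)$. A quarter turn corresponds to the Fourier transform, and these matrices generate the group. Consequently
$$H_\Sigma(M_gf)=(H_{g\Sigma g^T}f)\circ g,\qquad N_q(M_gf;\Sigma)=N_q(f;g\Sigma g^T).\tag{9}$$

Call $\Sigma$ *admissible* if $\det\Sigma\ge1$. Then $\Sigma=a\,gg^T$ with $a\ge1$ and $g\in SL_2(\mathbb R)$. By (9), $H_\Sigma f\ge0$ and $N_1(f;\Sigma)=\|f\|_2^2$. Hence
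$$N_q(f;\Sigma)^q\le N_\infty(f;\Sigma)^{q-1}\|f\|_2^2.\tag{10}$$

The *$\Sigma$-tiles* are the images under $\Sigma^{1/2}$ of the unit lattice cubes of $\mathbb R^{2d}$. Let $\mathcal A_\Sigma h$ be the function that equals, on each tile, the average of $h$ over that tile.

**Lemma 5.** *The following hold for $1\le q\le\infty$, with constants depending only on $d$.*

*(a) If $\Sigma,\Sigma'$ are admissible and $\Sigma\le b\Sigma'$ with $b\ge1$, then $N_q(f;\Sigma')\lesssim b^dN_q(f;\Sigma)$.*

*(b) If $\Sigma\ge I$ and $\Phi\in L^2(\mathbb R^{2d})$, then*
$$N_q(V^*\Phi;\Sigma)\lesssim\big\|\mathcal A_\Sigma|\Phi|^2\big\|_q,\qquad\big\|\mathcal A_\Sigma|Vf|^2\big\|_q\lesssim N_q(f;\Sigma).$$

*Proof.* The kernel of $VV^*$ and Cauchy–Schwarz give $|VV^*\Phi|^2\lesssim|\Phi|^2*G_{4I}$. So for $\Sigma\ge I$,
$$H_\Sigma(V^*\Phi)\lesssim|\Phi|^2*G_{\Sigma+3I}.\tag{11}$$

(a) By (9) we may assume $\Sigma'=aI$ with $a\ge1$. Taking $\Phi=Vf$ in (11),
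$$H_{aI}f\lesssim|Vf|^2*G_{(a+3)I}\lesssim b^d\,|Vf|^2*G_{(5ab-1)I}=b^d\,H_\Sigma f*G_{5abI-\Sigma}.$$
Now use Young's inequality.

(b) If $h\ge0$ and $\Sigma\le\Sigma'\le4\Sigma$, then $\|h*G_{\Sigma'}\|_q\sim\|\mathcal A_\Sigma h\|_q$. Indeed, a linear change of variables reduces this to $\Sigma=I$, where it is clear. The first inequality now follows from (11). The second follows from $|Vf|^2*G_\Sigma=H_\Sigma f*G_I$. ∎

We next put Proposition 4 in a rotation invariant form. Let $q_0=p_0/2=1+\frac1d$.

**Proposition 6.** *For $L\ge1$, every unit vector $\omega_0\in\mathbb R^2$ and every $f\in L^2$,*
$$\int_{S^1}N_{q_0}\big(f;L^{-2}I+L^2\omega^{\otimes2}\big)^{q_0}d\omega\lesssim_\epsilon L^\epsilon\,N_{q_0}\big(f;I+L^2\omega_0^{\otimes2}\big)^{q_0}.$$

*Proof.* Put $R=L^2$ and $f_\xi=\hat\phi(D-\xi)f$, so that $|Vf(x,\xi)|=|f_\xi(x)|$. Take $\chi,\tilde\chi\in C_c^\infty$ with $\sum_{k\in\mathbb Z^d}\chi(\cdot-k)=1$ and $\tilde\chi\chi=\chi$. Let $f^k=\chi(D-k)f$.

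The multiplier $\hat\phi(\cdot-\xi)\tilde\chi(\cdot-k)$ has a kernel of $L^1$ norm $O((1+|\xi-k|)^{-d-1})$. Therefore
$$N_{q_0}(f;u_tu_t^T)^{q_0}=\int\|U_tf_\xi\|_{p_0}^{p_0}\,d\xi\lesssim\sum_k\|U_tf^k\|_{p_0}^{p_0}.$$
By Proposition 4 and Galilean invariance, $\|U_tf^k\|_{p_0,R}\lessapprox\|Sf^k\|_{p_0}$, uniformly in $k$.

For $|\xi-k|\le1$, the multiplier $\chi(\cdot-k)/\hat\phi(\cdot-\xi)$ has a kernel of $L^1$ norm $O(1)$. So $\|Sf^k\|_{p_0}\lesssim\|Sf_\xi\|_{p_0}$ for these $\xi$, and
$$\sum_k\|Sf^k\|_{p_0}^{p_0}\lesssim\int\|Sf_\xi\|_{p_0}^{p_0}\,d\xi\sim N_{q_0}\big(f;\operatorname{diag}(1+R,1)\big)^{q_0}.$$
The last step holds because $H_{\operatorname{diag}(1+R,1)}f(\cdot,\xi)$ is $|f_\xi|^2$ convolved with a normalized Gaussian of width $R^{1/2}$. Using Lemma 5(a), we have shown that
$$\int_{-1}^1N_{q_0}(f;u_{Rt}u_{Rt}^T)^{q_0}\,dt\lessapprox N_{q_0}\big(f;\operatorname{diag}(R,1)\big)^{q_0}.\tag{12}$$

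By (9) for rotations, we may assume $\omega_0=e_2$. Apply (12) to $M_gf$ with $g=u_{\pm1}^T\operatorname{diag}(L^{-1},L)$. The matrix on the right becomes
$$(1,\pm1)^{\otimes2}+L^2e_2^{\otimes2}\gtrsim I+L^2e_2^{\otimes2}.$$
The matrix on the left becomes
$$L^{-2}(1,\pm1)^{\otimes2}+L^2(t,1\pm t)^{\otimes2}\lesssim L^{-2}I+L^2\omega^{\otimes2},$$
where $\omega$ is the direction of $(t,1\pm t)$. For $t\in[-1,1]$ and the two choices of sign, these directions cover a half circle, with angular speed $\sim1$. Lemma 5(a) completes the proof. ∎

## 5. The induction on scales

The following estimate is the heart of the paper.

**Theorem 7.** *Let $\frac12<\alpha\le1$ and $2\le p\le2+\frac2{d\alpha}$. For all $f\in L^2(\mathbb R^d)$,*
$$\frac1R\int_0^R\|VU_tf\|_p^p\,dt\lessapprox N_{p/2}\big(f;\operatorname{diag}(R^{2\alpha},R^{-1})\big)^{p/2}.$$

Put $q=1+\frac1{d\alpha}$. Fix an integer $m\ge2$; implicit constants may depend on $m$. Until further notice $R=\Lambda^{2m}$, with $\Lambda\ge2$ an integer. For $0\le k\le m$ put
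$$P_k=\operatorname{diag}(\Lambda^{-2k},\Lambda^{2k}),\qquad\mathcal E_k(f)=\int_0^1N_q(f;u_tP_ku_t^T)^q\,dt=\int_0^1\big\|VM_{P_k^{1/2}}U_tf\big\|_{2q}^{2q}\,dt.$$
The last expression shows that $\mathcal E_k^{1/(2q)}$ satisfies the triangle inequality.

For integers $0\le j<\Lambda^2$ let
$$t_j=j\Lambda^{-2},\qquad g_j=u_{t_j}\operatorname{diag}(\Lambda^{-1},\Lambda),\qquad f_j=M_{g_j}f.$$
Write $\operatorname{avg}_j$ for the average over these $j$. Since $g_ju_t=u_{t_j+t\Lambda^{-2}}\operatorname{diag}(\Lambda^{-1},\Lambda)$, (9) gives the exact recursion
$$\mathcal E_k(f)=\operatorname{avg}_j\mathcal E_{k-1}(f_j).\tag{13}$$

For $r\in\mathbb Z$ and $|s|\le\frac12$ define
$$\Sigma_{r,s}=I+\Lambda^{2r}(1,s)^{\otimes2},\qquad\kappa_r(f)=\inf_{|s|\le1/2}N_\infty(f;\Sigma_{r,s}).$$
For $r\ge0$, $\kappa_r(f)$ measures the largest average of $|Vf|^2$ over a product of $d$ rectangles of size $\Lambda^r\times1$, for the most favourable common slope $s$. By Lemma 5(a),
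$$\kappa_r(f)\lesssim\Lambda^{2d|r-r'|}\kappa_{r'}(f),\qquad\kappa_0(f)\sim\|Vf\|_\infty^2.\tag{14}$$
In particular, $0<\kappa_r(f)<\infty$ when $f\ne0$.

**Lemma 8.** *Let $f\in L^2$ be nonzero. There are decompositions $f_j=\sum_\beta f_{j,\beta}$, where $\beta\ge1$ runs over $O(\log\Lambda)$ powers of $2$, such that*
$$\operatorname{avg}_j\|f_{j,\beta}\|_2^2\lessapprox\beta^{-1/d}\|f\|_2^2,\tag{15}$$
$$\kappa_r(f_{j,\beta})\lesssim\min\big(\beta\,\kappa_{r+1}(f),\ \kappa_{r-1}(f)\big)\qquad(1\le r\le m),\tag{16}$$
$$\kappa_r(f_{j,\beta})\lesssim\Lambda^{2d}\kappa_{r-1}(f)\qquad(r\le0).\tag{17}$$

*Proof.* **Keeping the old slope.** Let $|s|\le\frac12$. Then
$$g_j^{-1}(1,s)=\Lambda(1-t_js)\,(1,s'),\qquad s'=\frac{s}{\Lambda^2(1-t_js)},\qquad|s'|\le\Lambda^{-2}.$$
Since $|\Lambda s'|\le1$, we also have
$$g_j^{-1}(g_j^{-1})^T\lesssim\operatorname{diag}(\Lambda^2,\Lambda^{-2})\lesssim I+\Lambda^2(1,s')^{\otimes2}.$$
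Hence $g_j^{-1}\Sigma_{r-1,s}(g_j^{-1})^T$ is $\lesssim\Sigma_{r,s'}$ when $r\ge1$, and is $\lesssim\Lambda^2\Sigma_{r,s'}$ when $r\le0$. By (9) and Lemma 5(a),
$$\kappa_r(f_j)\lesssim\kappa_{r-1}(f)\quad(r\ge1),\qquad\kappa_r(f_j)\lesssim\Lambda^{2d}\kappa_{r-1}(f)\quad(r\le0).\tag{18}$$

**Choosing a new slope.** Let $1\le r\le m$, $L=\Lambda^{r+1}$ and $s\in[\frac14,\frac12]$. Then
$$g_j(1,s)=\Lambda s\,(t',1),\qquad t'=(j+1/s)\Lambda^{-2}\in[0,2].$$
Also $g_jg_j^T\gtrsim\Lambda^{-2}I\ge L^{-2}I$. So, if $\omega$ is the direction of $(t',1)$,
$$g_j\Sigma_{r,s}g_j^T\gtrsim L^{-2}I+L^2\omega^{\otimes2}.$$
When $j$ and $s$ are chosen uniformly at random, $t'$ has a bounded probability density, and hence so does $\omega$. By Lemma 5(a) and Proposition 6, for every $|s_0|\le\frac12$,
$$\operatorname{avg}_j\int_{1/4}^{1/2}N_{q_0}(f_j;\Sigma_{r,s})^{q_0}\,ds\lessapprox N_{q_0}(f;\Sigma_{r+1,s_0})^{q_0}.$$
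Apply (10) on the right and take the infimum over $s_0$. For each $j$, choose $s_{j,r}\in[\frac14,\frac12]$ at which the integrand is at most its mean. We obtain
$$\operatorname{avg}_jN_{q_0}(f_j;\Sigma_{r,s_{j,r}})^{q_0}\lessapprox\kappa_{r+1}(f)^{1/d}\|f\|_2^2.\tag{19}$$

**The decomposition.** Define functions on $\mathbb R^{2d}$ by
$$\rho_{j,r}=\frac{\mathcal A_{\Sigma_{r,s_{j,r}}}|Vf_j|^2}{\kappa_{r+1}(f)},\qquad\rho_j=\max(1,\rho_{j,1},\dots,\rho_{j,m}).$$
By (14) and (18), $\rho_j\lesssim\Lambda^{O(m)}$. For $h\ge0$ we have $\int(\mathcal A_\Sigma h)^{1/d}h=\|\mathcal A_\Sigma h\|_{q_0}^{q_0}$. So (19) and Lemma 5(b), summed over $r$, give
$$\operatorname{avg}_j\int\rho_j^{1/d}\,|Vf_j|^2\lessapprox\|f\|_2^2.\tag{20}$$
Put
$$\Omega_{j,\beta}=\{\beta\le\rho_j<2\beta\},\qquad f_{j,\beta}=V^*(1_{\Omega_{j,\beta}}Vf_j).$$
These functions sum to $f_j$, and (15) follows from (20) because $\|V^*\|\le1$.

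By Lemma 5(b), $N_\infty(f_{j,\beta};\Sigma)\lesssim N_\infty(f_j;\Sigma)$ for every $\Sigma\ge I$. Thus (18) gives (17) and the second bound in (16).

Finally, on any $\Sigma_{r,s_{j,r}}$-tile that meets $\Omega_{j,\beta}$, the average of $|Vf_j|^2$ is less than $2\beta\kappa_{r+1}(f)$. Lemma 5(b) then gives the first bound in (16). ∎

*Proof of Theorem 7.* Let $X_k$ be the random walk with $X_0=0$ and independent steps, equal to $+1$ with probability $\alpha$ and to $-1$ with probability $1-\alpha$. Define
$$\mathcal K_k(f)=\prod_r\kappa_r(f)^{\mathbb P(X_k=r)},\qquad\pi_k=\mathbb P(X_k\le0).$$
We claim that for $0\le k\le m$ and all $f\in L^2$,
$$\mathcal E_k(f)\lessapprox\Lambda^{12(\pi_0+\dots+\pi_{k-1})}\,\mathcal K_k(f)^{q-1}\|f\|_2^2.\tag{21}$$
For $k=0$ this follows from (10) and Lemma 5(a).

Let $k\ge1$, assume (21) for $k-1$, and apply Lemma 8 to $f$. Taking a weighted geometric mean of the two bounds in (16) gives
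$$\kappa_r(f_{j,\beta})\lesssim\beta^\alpha\,\kappa_{r+1}(f)^\alpha\,\kappa_{r-1}(f)^{1-\alpha}\qquad(1\le r\le m).$$
By (17) and (14), the same holds for $r\le0$ with an extra factor $\Lambda^{6d}$. Raise these inequalities to the powers $\mathbb P(X_{k-1}=r)$ and multiply. By the definition of the walk,
$$\mathcal K_{k-1}(f_{j,\beta})\lesssim\Lambda^{6d\pi_{k-1}}\beta^\alpha\,\mathcal K_k(f).$$
Since $\alpha(q-1)=1/d$ and $d(q-1)\le2$, it follows that
$$\mathcal K_{k-1}(f_{j,\beta})^{q-1}\lesssim\Lambda^{12\pi_{k-1}}\beta^{1/d}\,\mathcal K_k(f)^{q-1}.$$
Now (13), the triangle inequality and the induction hypothesis give
$$\mathcal E_k(f)\lessapprox\sum_\beta\operatorname{avg}_j\mathcal E_{k-1}(f_{j,\beta})\lessapprox\Lambda^{12(\pi_0+\dots+\pi_{k-1})}\,\mathcal K_k(f)^{q-1}\sum_\beta\beta^{1/d}\operatorname{avg}_j\|f_{j,\beta}\|_2^2.$$
By (15), the powers of $\beta$ cancel. This proves (21).

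The variable $X_k$ has mean $(2\alpha-1)k$ and variance at most $k$. Chebyshev's inequality gives $\pi_k\le(2\alpha-1)^{-2}k^{-1}$ for $k\ge1$. Hence $\sum_{k<m}\pi_k\le C_\alpha\log m$, with $C_\alpha$ independent of $m$.

Let $r_*=(2\alpha-1)m$ and $\Sigma_*=\operatorname{diag}(R^{2\alpha-1},1)=\operatorname{diag}(\Lambda^{2r_*},1)$. Taking $s=0$ and using Lemma 5(a),
$$\kappa_r(f)\lesssim\Lambda^{2d|r-r_*|}N_\infty(f;\Sigma_*).$$
Since $\mathbb E|X_m-r_*|\le\sqrt m$, we get $\mathcal K_m(f)\lesssim\Lambda^{2d\sqrt m}N_\infty(f;\Sigma_*)$. Put $P=\operatorname{diag}(R^{-1},R)$. As $\Lambda=R^{1/(2m)}$, the case $k=m$ of (21) yields
$$\int_0^1N_q(f;u_tPu_t^T)^q\,dt\lesssim_{m,\epsilon}R^{\epsilon+C'_\alpha/\sqrt m}\,N_\infty(f;\Sigma_*)^{q-1}\|f\|_2^2,\tag{22}$$
with $C'_\alpha$ independent of $m$.

Every $R\ge1$ is comparable, with constants depending on $m$, to some $\Lambda^{2m}$. So by Lemma 5(a), (22) holds for all $R\ge1$. Since $m$ is arbitrary, the power of $R$ in (22) can be replaced by $R^\epsilon$.

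It remains to interpolate. For each $\Sigma_*$-tile $\Delta$, take the Hilbert space $L^2(\Delta,dZ/|\Delta|)$. On their $\ell^2$-sum define
$$\mathcal T\Phi(t,Z)=\big(VM_{P^{1/2}}U_tV^*\Phi\big)(Z),$$
with the measure $dt\,dZ/|\Delta|$ on $[0,1]\times\mathbb R^{2d}$. We check the hypotheses of Lemma 3 with $p_1=2q$. The $L^2$ bound is clear. The $L^\infty$ bound follows from Lemma 5(a) and (b). The third bound follows from (22) and Lemma 5(b).

Apply Lemma 3 to $\Phi=Vf$, and use Lemma 5(b) once more. For $2\le p\le2q$ we obtain
$$\int_0^1N_{p/2}(f;u_tPu_t^T)^{p/2}\,dt\lessapprox N_{p/2}(f;\Sigma_*)^{p/2}.$$
Finally, replace $f$ by $M_gf$ with $g=P^{-1/2}$. By (9), the two matrices become $u_{Rt}u_{Rt}^T$ and $\operatorname{diag}(R^{2\alpha},R^{-1})$. This is Theorem 7. ∎

## 6. Proofs of Theorem 1 and Corollary 2

The case $\alpha=\frac12$ of Theorem 1 follows from [BD] and Hölder's inequality. So let $\alpha=\max_i\alpha_i>\frac12$, and put $\Sigma=\operatorname{diag}(R^{2\alpha},R^{-1})$. The next lemma is a version of the local orthogonality behind refined flat decoupling [DGW, Proposition 4.1].

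**Lemma 9.** *Let $f=\sum_Bf_B$ be a finite sum over boxes $B$ of the tiling in Section 1, with $f_B\in L^2$ and $\operatorname{supp}\widehat{f_B}\subset B$. For $2\le p<\infty$,*
$$N_{p/2}(f;\Sigma)^{p/2}\lesssim R^{|\vec\alpha|(\frac p2-1)}\sum_B\|f_B\|_p^p.$$

*Proof.* By Lemma 5(a) we may replace $\Sigma$ by $\Sigma'=\operatorname{diag}(R+R^{2\alpha},R^{-1})$. Let $\Pi_\xi=\hat\phi(R^{1/2}(D-\xi))$. By (9),
$$H_{\Sigma'}f(\cdot,\xi)=R^{d/2}\,|\Pi_\xi f|^2*h,$$
where $h$ is a normalized Gaussian of width $R^\alpha$ on $\mathbb R^d$.

Choose $\psi$ with $h\le|\psi|^2$, $\|\psi\|_2\lesssim1$ and $\operatorname{supp}\hat\psi\subset\{|\xi|\le R^{-\alpha}\}$. Since $R^{-\alpha}\le R^{-\alpha_i}$ for all $i$, the $R^{-\alpha}$-neighbourhoods of the boxes have bounded overlap. Plancherel's theorem therefore gives
$$|\Pi_\xi f|^2*h\lesssim\sum_B|\Pi_\xi f_B|^2*|\psi|^2.$$

Let $\xi_B$ be the centre of $B$ and $a_B(\xi)=(1+R^{1/2}|\xi-\xi_B|)^{-d-1}$. As $B$ has diameter $O(R^{-1/2})$, we have $\|\Pi_\xi f_B\|_p^2\lesssim a_B(\xi)\|f_B\|_p^2$. Also $\sum_Ba_B(\xi)\lesssim R^{|\vec\alpha|-d/2}$. By the inequalities of Minkowski, Young and Hölder,
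$$\int H_{\Sigma'}f(x,\xi)^{p/2}\,dx\lesssim R^{\frac{dp}4}R^{(|\vec\alpha|-\frac d2)(\frac p2-1)}\sum_Ba_B(\xi)\|f_B\|_p^p.$$
Integrating in $\xi$, and using $\int a_B\lesssim R^{-d/2}$, proves the lemma. ∎

*Proof of Theorem 1.* Let $f$ be as in Lemma 9, with $\operatorname{supp}\hat f\subset[-2,2]^d$. Then $\|U_tf\|_p\lesssim\|VU_tf\|_p$. To see this, divide by the multiplier $\hat\phi(\cdot-\xi)$ for $|\xi|\le1$, as in Proposition 6.

For $\ell\in\mathbb Z$ we have $\Sigma\lesssim(1+|\ell|)^2u_{\ell R}\Sigma u_{\ell R}^T$, because $R\le R^{2\alpha}$. Apply Theorem 7 to $U_{\ell R}f$, and then use (9), Lemma 5(a) and Lemma 9. This gives
$$\frac1R\int_{\ell R}^{(\ell+1)R}\|U_sf\|_p^p\,ds\lessapprox(1+|\ell|)^{dp}R^{|\vec\alpha|(\frac p2-1)}\sum_B\|f_B\|_p^p.\tag{23}$$

Now let $F$ be as in (1). After dilating the last variable by a factor of $2$, $\widehat F(\xi,\tau)$ is supported where $\xi\in[-2,2]^d$ and $|\tau-|\xi|^2/2|\le C/R$. Choose a Schwartz function $\zeta$ on $\mathbb R$ with $\hat\zeta=1$ on $[-C,C]$. Taking Fourier transforms shows that
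$$F(\cdot,t)=\frac1R\int\zeta(s/R)\,U_s[F(\cdot,t-s)]\,ds.$$
By Hölder's inequality and a translation in $t$,
$$\|F\|_p^p\lesssim\int_{\mathbb R}\frac1R\int_{\mathbb R}|\zeta(s/R)|\,\big\|U_s[F(\cdot,t)]\big\|_p^p\,ds\,dt.$$
For each $t$, apply (23) with $f=F(\cdot,t)$ and $f_B=\mathcal P_\gamma F(\cdot,t)$, where $\gamma$ lies over $B$. Sum over $\ell$ using the rapid decay of $\zeta$, and integrate in $t$. The result is
$$\|F\|_p^p\lessapprox R^{|\vec\alpha|(\frac p2-1)}\sum_\gamma\|\mathcal P_\gamma F\|_p^p,$$
which is (1). ∎

*Proof of Corollary 2.* Put $R=N^{2-\sigma}$ and $\alpha=1/(2-\sigma)$. Then $R^\alpha=N$ and $2+\frac2{d\alpha}=2+\frac{4-2\sigma}d$. By changing the phases of the $a_k$, we may assume $J=[0,N^{-\sigma}]$.

Take a Schwartz function $\Psi$ with $|\Psi|\ge1$ on $[0,1]^n$ and $\operatorname{supp}\widehat\Psi\subset(0,c)^n$, where $c$ is small. Apply Theorem 1, with $\vec\alpha=(\alpha,\dots,\alpha)$, to
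$$F(y,s)=\Psi\Big(\frac{(y,s)}R\Big)\sum_ka_k\,e\Big(\frac{k\cdot y}N+\frac{|k|^2s}{N^2}\Big).$$
Each term has its spectrum in its own cap $\gamma$, and $\|\mathcal P_\gamma F\|_p^p\sim R^n|a_k|^p$. Restrict the left side of (1) to $[0,R]^n$, and substitute $y=Nx$, $s=N^2t$. The sum is $N$-periodic in each $y_i$ and $N\le R$, so the corollary follows. ∎
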